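\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[2]{\smallskip\noindent{\bfseries Step #1: }{\it #2}}

\begin{document}

\title[Nearly grazing orbits and the Liouville entropy]{Asymptotic formulae for nearly grazing orbits and non-maximality of the Liouville entropy for Sinai billiards and hard ball gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Liouville measure of a Sinai billiard is never a measure of maximal entropy, either for the collision map or for the flow. This holds in every dimension, with finite or infinite horizon, and it also holds for the gas of $N$ hard balls on a torus. For planar tables it answers a question left open by Baladi-Demers~\cite{BD} and by De Simoi-Leguil-Vinhage-Yang~\cite{DSLVY}. In the planar periodic case, as in Gogolev's proof of the Foulon conjecture~\cite{G}, we compare the asymptotics of lengths and of Jacobians along shadowing orbits. Our orbits shadow loops which begin and end with a nearly tangential collision. Reconnecting such loops barely changes their total length, while the Jacobian changes by a cross-ratio which can be made arbitrarily large. We also show that no planar Sinai billiard with finite horizon has the same Lyapunov exponent on all of its regular periodic orbits.
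\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Statement of the results}

Let $\Gamma$ be a lattice in $\R^d$, $d\ge2$. Consider a non-empty, locally finite, $\Gamma$-invariant family of closed convex domains with $C^3$ boundary, called \emph{scatterers}. We assume that any two boundaries are transverse, and that the points lying on three boundaries form a set of zero $(d-2)$-dimensional measure. Removing the interiors of the scatterers from $\R^d/\Gamma$ gives a \emph{table} $Q$, which we assume to have non-empty interior. We are interested in two classes of tables.
\begin{itemize}
\item \emph{Sinai tables.} The scatterers are compact, pairwise disjoint, and have positive definite second fundamental form. The horizon is \emph{finite} if every line meets the interior of a scatterer.
\item \emph{Hard ball tables.} Take $N\ge2$ elastic balls with arbitrary positive masses and common radius $r_0<1/4$ on $\R^k/\Z^k$, $k\ge2$. Fix the energy, set the total momentum to zero and factor out translations. This gives a table of dimension $k(N-1)$ whose scatterers are cylinders. As is customary, we assume that its interior is connected, which is the case for small $r_0$.
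\end{itemize}

A trajectory is \emph{regular} if it has finitely many contacts with the scatterers in every bounded time interval, and each contact is a transverse reflection at a point of exactly one scatterer. Let $\nn$ be the outer unit normal of the scatterers, and let $M$ be the space of \emph{collisions} $(q,v)$, where $q\in\partial Q$, $|v|=1$ and $\langle v,\nn\rangle>0$. We write $T$ for the collision map and $\tau$ for the free flight time. The Liouville measure $\mu$ of $T$ is the probability proportional to $\langle v,\nn\rangle\,dq\,dv$. Its entropy $h(\mu)$ is finite~\cite{KS,Ch97}, and its suspension is the Liouville measure $m$ of the flow.

\begin{theorem}
\label{thm_main}
Let $Q$ be a Sinai table of any dimension, with finite or infinite horizon, or a hard ball table. Then there is a $T$-invariant probability measure $\nu$, carried by regular orbits, such that $\int\tau\,d\nu<\infty$,
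$$
h(\nu)>h(\mu)\qquad\text{and}\qquad
\frac{h(\nu)}{\int\tau\,d\nu}>\frac{h(\mu)}{\int\tau\,d\mu}.
$$
Thus the Liouville measure does not have maximal entropy, either for the collision map or for the flow.
\end{theorem}

The proof applies to every table which satisfies the Chernov-Sinai Ansatz, see Definition~\ref{def_ansatz}.

The study of systems whose smooth measure has maximal entropy goes back to Katok~\cite{Ka}. Among negatively curved metrics they are the locally symmetric ones~\cite{Ka,O}, and among smooth volume-preserving Anosov flows in dimension $3$ they are the algebraic ones~\cite{G}. For planar Sinai tables with finite horizon, Baladi and Demers~\cite{BD} constructed the unique measure of maximal entropy of $T$ under a sparse recurrence condition. Climenhaga and Day~\cite{CD} removed this condition, and the flow is treated in~\cite{BCD}. Baladi and Demers showed that their measure differs from $\mu$ unless all regular periodic orbits have the same Lyapunov exponent. De Simoi, Leguil, Vinhage and Yang~\cite{DSLVY} gave a further necessary condition for equality: the Birkhoff normal form must be linear at every regular periodic orbit with a homoclinic intersection. These conditions can be tested on a given table, but they leave open whether exceptional tables exist. Theorem~\ref{thm_main} shows that there are none. In particular, since both measures are ergodic, the measure of~\cite{BD,CD} is always singular with respect to $\mu$. For the planar map with infinite horizon, the topological entropy was known to be infinite~\cite{Ch91}.

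The exceptional periodic data of~\cite{BD} do not occur either. For a regular periodic orbit $\gamma$ of a planar table, let $n(\gamma)$ be the number of its collisions, $L(\gamma)$ its length, and $\lambda(\gamma)>1$ the modulus of its unstable multiplier.

\begin{theorem}
\label{thm_periodic}
Let $Q$ be a planar Sinai table with finite horizon. There are no constants $h_1,h_2$ such that $\log\lambda(\gamma)=h_1n(\gamma)+h_2L(\gamma)$ for all regular periodic orbits $\gamma$.
\end{theorem}

The proof of Theorem~\ref{thm_main} also gives the following.

\begin{corollary}
\label{cor_holder}
Let $Q$ be a Sinai table with finite horizon, of any dimension. Then $\mu$ is not an equilibrium state of $\varphi+b\tau$ for any H\"older function $\varphi\colon M\to\R$ and any $b\in\R$.
\end{corollary}

\subsection*{Organization}

Section~2 recalls the unfolding of trajectories and the Ansatz, introduces coordinates near a tangency, and states a tail estimate whose proof is given in Appendix~\ref{app}. In Section~3 we construct the shadowing orbits and find their periods. Section~4 computes their multipliers. The three results above are proved in Section~5.

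\subsection*{Comments}

The strategy for Theorem~\ref{thm_periodic} is taken from~\cite{G}, which develops an idea of~\cite{DSLVY}. Maximality of the smooth measure should synchronize lengths and Jacobians, so one looks for a term in the asymptotics of the Jacobians which is absent from the asymptotics of the lengths. In those papers the small parameter is the distance to a periodic orbit; here it is the angle of a collision. The proof of Theorem~\ref{thm_periodic} follows this plan literally. For Theorem~\ref{thm_main} we have no thermodynamic formalism from which to obtain synchronization. We read the same cross-ratio from the density of $\mu$ and convert it directly into a gain of entropy.

Several other ideas are borrowed. The unfolding is due to Burago, Ferleger and Kononenko~\cite{BFK}. The appendix adapts the tail bound of Sinai and Chernov~\cite{SC,KSS}. Increasing entropy by local rearrangements goes back to Lanford and Ruelle~\cite{LR}, and reconnecting orbits at a close encounter is familiar from the work of Sieber and Richter~\cite{SR}. Nearly grazing orbits were used in~\cite{CDLZ} to produce large Lyapunov exponents on tables with a grazing periodic orbit. The hard ball case relies on Sim\'anyi's proof of the Ansatz~\cite{Sim}.

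\section{Preliminaries}

\subsection{Unfolding}

Let $(B_j)$ be a sequence of scatterers with $B_j\ne B_{j+1}$. Take copies $E_j$ of $\R^d$, called \emph{sheets}, and glue $E_{j-1}$ to $E_j$ along $B_j$. By Reshetnyak's gluing theorem~\cite[Chapter~II.11]{BH}, the resulting \emph{unfolding} is a CAT(0) space in which the sheets are convex. Its projection to $\R^d$ is $1$-Lipschitz. A regular trajectory whose \emph{itinerary} is $(B_j)$ lifts to a local geodesic, and hence to a geodesic~\cite{BFK}. We use the same letter for a curve and for its projection. Two facts will be used repeatedly.
\begin{itemize}
\item[(U1)] The distance to a geodesic is a convex $1$-Lipschitz function. If two geodesic segments have $\sigma$-close endpoints, then their constant speed parametrizations are $\sigma$-close throughout~\cite[Chapter~II.2]{BH}.
\item[(U2)] Suppose that a geodesic stays over a ball which meets only one scatterer $B$. Then either it is straight, or it makes one transverse reflection off $B$ and meets $B$ nowhere else.
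\end{itemize}
To see (U2), note that over such a ball the unfolding consists of single sheets and of pairs of sheets glued along $B$. A shortest path which visits $B$ on its way between two given points has one of the two stated forms.

A point of a geodesic is \emph{singular} if it projects into two scatterers, or if it projects into one scatterer and is not a transverse reflection. A geodesic without singular points projects to a regular trajectory, which reflects exactly when the geodesic passes to the next sheet.

\subsection{Sufficiency and the Ansatz}

By a Jacobi field along a regular segment we mean the normal component $J$ of the variation of a family of trajectories. It is affine on each free flight, and $|J|$ is continuous and convex. The segment is \emph{sufficient} if no non-zero Jacobi field has $J'=0$ on all of its free flights. We need a nonlinear version of this property.

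\begin{definition}
A regular trajectory $x$ is \emph{$C$-rigid} on a compact interval $I$ if the following holds in every unfolding which contains $x|_I$. Whenever $\gamma$ is a geodesic and $\rho(t)=\dist(x(t),\gamma)$ is at most $1/C$ on $I$, we have
$$
\max_I\rho\le C\big(\max_I\rho-\min_I\rho\big).
$$
\end{definition}

Such a trajectory is $(C+1)$-rigid on any larger interval. If $\rho$ is also monotone on $I$, then $\min_I\rho\le(1-1/C)\max_I\rho$. Since a bounded convex function on $\R$ is constant, a bi-infinite trajectory which is $C$-rigid on some interval satisfies
\begin{equation}
\label{eq_unique}
\sup_{\R}\rho\le1/C\quad\Longrightarrow\quad\rho\equiv0.
\end{equation}

\begin{lemma}
\label{lemma_rigid}
Let $x|_{[a,b]}$ be a sufficient segment whose endpoints lie outside the scatterers. There is $C$ such that every trajectory whose position and velocity at time $a$ are close enough to those of $x$ is $C$-rigid on $[a,b]$.
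\end{lemma}

\begin{proof}
Otherwise there are trajectories $x_k\to x$ and geodesics $\gamma_k$ such that $\sigma_k=\max\rho_k\to0$ and $\rho_k/\sigma_k\to1$ uniformly on $[a,b]$. By (U1), the piece of $\gamma_k$ between the points nearest to $x_k(a)$ and $x_k(b)$ converges to $x$. It cannot be straight near a reflection of $x$. So, by (U2), for large $k$ it is a regular trajectory with the same itinerary.

Inside a free flight, $\rho_k(t)$ is the Euclidean distance from $x_k(t)$ to the corresponding line of $\gamma_k$. Hence the initial lines of $x_k$ and $\gamma_k$ are $O(\sigma_k)$-close. Transverse reflections act on lines by $C^1$ maps. Therefore a subsequence of $\rho_k/\sigma_k$ converges inside the free flights to $|J|$, where $J$ is a Jacobi field along $x$. Then $|J|\equiv1$, which forces $J'=0$ and contradicts sufficiency.
\end{proof}

Let $\Sigma_1\subset Q\times S^{d-1}$ be the set of unit vectors tangent to a scatterer, and let $\Sigma_2$ be the set of unit vectors based at points of $Q$ which lie on two scatterers. The compact set $\Sigma=\Sigma_1\cup\Sigma_2$ lies in a finite union of manifolds of dimension $2d-3$, and we equip it with their volume.

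\begin{definition}
\label{def_ansatz}
A table satisfies the \emph{Chernov-Sinai Ansatz} if, for almost every vector in $\Sigma_1$ and almost every vector in $\Sigma_2$ which points into $Q$, the trajectory is regular for all $t>0$ and contains a sufficient segment.
\end{definition}

\begin{lemma}
Sinai tables and hard ball tables satisfy the Ansatz.
\end{lemma}

\begin{proof}
For hard balls this is the theorem of Sim\'anyi~\cite{Sim} which completed the proof of the Boltzmann-Sinai hypothesis; see~\cite{KSS} for the formulation. Our standing assumptions hold for these tables. Two cylinders of the same pair of balls are disjoint, and cylinders of different pairs have independent normals. The intersection of two boundaries is a connected analytic manifold which is not contained in a third boundary.

For a Sinai table $\Sigma_2$ is empty. The lines tangent to a scatterer form a hypersurface, whose tangent space consists of the Jacobi fields with $J\perp\nn$ at the point of tangency. Suppose that a trajectory is tangent at time $0$ and has its next tangency at time $t_1$, with normal $\nn_1$. Convexity of $|J|$ excludes conjugate points, so there is a Jacobi field with $J(0)=0$ and $J(t_1)=\nn_1$. Hence the two tangency conditions are transverse. There are countably many finite itineraries, so almost every vector in $\Sigma_1$ has no further tangency.

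Since $J'(0)$ is unconstrained, the direction map $\Sigma_1\to S^{d-1}$ is a submersion. Thus almost every tangent ray is dense in the torus and meets a scatterer. Finally, a segment which contains one transverse reflection off a positively curved boundary is sufficient.
\end{proof}

From now on $Q$ is any table which satisfies the Ansatz.

\subsection{Coordinates near a tangency}
\label{subsec_coord}

For $w=(q,u)\in\Sigma_1$, let $\kappa(w)\ge0$ be the normal curvature of the scatterer in the direction $u$. A sufficient segment must reflect at a curved point. So we can fix $w_*=(q_*,u_*)\in\Sigma_1$ such that $q_*$ lies on only one scatterer $B_*$, $\kappa(w_*)>0$, and $w_*$ has the property stated in the Ansatz. Fix $r<1/10$ such that the ball of radius $10r$ about $q_*$ embeds in the torus and meets only $B_*$. Fix $R>1$ such that Lemma~\ref{lemma_rigid} applies to the trajectory of $w_*$ on $[r,R]$.

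The geodesic flow $g^s$ of $\partial B_*$ is generated by the $C^1$ vector field $\dot q=u$, $\dot u=-\kappa\nn$ on $\Sigma_1$. Choose $C^1$ coordinates $w=(a,y)\in\R\times\R^{2d-4}$ near $w_*$ in which $g^s(a,y)=(a+s,y)$. When $d=2$ there is no variable $y$. Let $\ell(w)$ be the oriented line $q+\R u$. Since $\kappa>0$, the map $\ell$ is an immersion, and so it is bi-Lipschitz near $w_*$.

A collision close to $w_*$ has the form $(q,u\cos\alpha+\nn\sin\alpha)$, where $w=(q,u)=(a,y)$ is its \emph{base} and $\alpha>0$ is small. We give it the coordinates $(\xi,\eta,y)$, where
$$
\xi=a+\frac{\alpha}{\kappa(w)},\qquad \eta=a-\frac{\alpha}{\kappa(w)}.
$$

\begin{lemma}
\label{lemma_coord}
The following holds near $w_*$.
\begin{enumerate}
\item $d\mu\asymp(\xi-\eta)\,d\xi\,d\eta\,dy$.
\item The incoming and outgoing lines of a collision are $O((\xi-\eta)^2)$-close to $\ell(\xi,y)$ and $\ell(\eta,y)$, respectively.
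\item Suppose that a collision has $\xi-\eta=O(\eps)$, and that its incoming and outgoing lines are $O(\eps^2)$-close to those of a second collision with $B_*$. Then the coordinates of the two collisions differ by $O(\eps^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The measure $\mu$ is proportional to $\sin\alpha\cos^{d-2}\alpha\,d\alpha\,dq\,du$, which gives (1). We have $g^sw=(q+su,u-s\kappa\nn)+O(s^2)$. For $s=\pm\alpha/\kappa$, the line $\ell(g^sw)$ therefore passes within $O(\alpha^2)$ of $q$ and has direction $u\mp\alpha\nn+O(\alpha^2)$. This is (2).

In (3), the second collision is close to the first because $B_*$ is convex and $\kappa>0$. Its two directions differ by $O(\eps)$, so its angle is $O(\eps)$. Now apply (2) to both collisions and use that $\ell$ is bi-Lipschitz.
\end{proof}

Thus $\xi$ records the past of a collision and $\eta$ records its future. The density $\xi-\eta$ is far from being a product of a function of $\xi$ and a function of $\eta$. This is the source of the cross-ratio.

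\subsection{The tail estimate}

Fix a small closed coordinate box $U$ centered at $w_*$. Let $\cC_\eps$ be the set of collisions with base in $U$ and $\xi-\eta\le4\eps$, so that $\mu(\cC_\eps)\asymp\eps^2$. We take $U$ so small that every trajectory which starts at a collision sufficiently close to $U$ is $C_0$-rigid on $[r,R]$, for a fixed $C_0>1$. We may also assume that it stays a definite distance away from all scatterers for $r/3\le|t|\le9r$. The forward trajectory of $w_*$ is regular, so we may assume further that, for small $\eps$, visits to $\cC_\eps$ are more than $2R+2$ apart in time.

\begin{proposition}
\label{prop_tail}
For every $K>0$ there are Borel sets $\cG_\eps\subset\cC_\eps$ with $\mu(\cC_\eps\setminus\cG_\eps)=o(\eps^2)$ which have the following property for small $\eps$. Let $x|_{[0,L]}$, $L>0$, be a regular segment which starts and ends with collisions in $\cG_\eps$. Then, in any unfolding which contains $x$, a geodesic segment whose endpoints are $K\eps^2$-close to $x(r)$ and $x(L-r)$ has no singular points.
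\end{proposition}

\section{Asymptotic formula for the periods}
\label{sec_periods}

We introduce a second parameter $\omega\in(0,1/2)$, and we always take $\eps$ sufficiently small in terms of $\omega$. The constants $c,C,K$ and those in $O(\cdot)$ are independent of both $\omega$ and $\eps$.

Let $U'$ be the box concentric with $U$ and of half its size. For $(a_0,y_0)\in U'$ define two disjoint subsets of $\cC_\eps$:
\begin{align*}
A_1&=\{\xi-a_0\in[\omega\eps,2\omega\eps],\ \ a_0-\eta\in[\eps,2\eps],\ \ |y-y_0|\le\eps^2\},\\
A_2&=\{\xi-a_0\in[\eps,2\eps],\ \ a_0-\eta\in[\omega\eps,2\omega\eps],\ \ |y-y_0|\le\eps^2\}.
\end{align*}
A \emph{loop} is a regular segment of positive length which starts and ends in $(A_1\cup A_2)\cap\cG_\eps$.

Let $x_k|_{[0,L_k]}$, $k\in\Z$, be loops. Lift them to $\R^d$ so that the end of $x_k$ and the start of $x_{k+1}$ are close to the same translate of $q_*$. Concatenate their itineraries, counting the common scatterer once, and form the unfolding. The collisions with these common scatterers will be called \emph{junctions}.

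\begin{proposition}
\label{prop_shadow}
If the constant $K$ which defines $\cG_\eps$ is large enough, then for every sequence of loops there is a regular trajectory $\gamma$ with the concatenated itinerary and the following properties.
\begin{enumerate}
\item Each $x_k([r,L_k-r])$ lies within $K\eps^2$ of $\gamma$, and $\gamma$ is the only complete geodesic with this property.
\item If $x_k$ ends at $(\xi,\eta,y)$ and $x_{k+1}$ starts at $(\xi',\eta',y')$, then the junction between them has coordinates $(\xi,\eta',y_0)+O(\eps^2)$.
\item The length of $\gamma$ between the two junctions adjacent to $x_k$ is $L_k+O(\eps)$.
\item If a collision of $\gamma$ other than a junction has coordinates $(a_0,a_0,y_0)+O(\eps)$, then the corresponding collision of the loop has the same coordinates up to $O(\eps^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{1}{A broken geodesic.}

In the notation of (2), we have $2\omega\eps\le\xi-\eta'\le4\eps$. Let $z$ be the trajectory which at time $0$ has the collision $(\xi,\eta',y_0)$. By Lemma~\ref{lemma_coord}(2), its incoming line is $O(\eps^2)$-close to the last line of $x_k$, and its outgoing line is $O(\eps^2)$-close to the first line of $x_{k+1}$.

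Follow $x_k$ on $[r,L_k-r]$, go straight to $z(-r/2)$, follow $z$ up to $z(r/2)$, and go straight to $x_{k+1}(r)$. Doing this for all $k$ gives a unit speed broken geodesic $P$ in the unfolding. It has four breaks near each junction. Each break has angle $O(\eps^2)$ and occurs away from the scatterers, where the unfolding is locally Euclidean.

\step{2}{Straightening.}

For $t_1<t_2$, let $\rho(t)$ be the distance from $P(t)$ to the geodesic joining $P(t_1)$ and $P(t_2)$, and put $\sigma=\max_{[t_1,t_2]}\rho$. By (U1), $\rho$ is convex between the breaks, and its derivative drops by at most $O(\eps^2)$ at each break.

If $\sigma>0$, the maximum is attained at a break $t_0$, and there the left derivative is non-negative. Hence $\rho'\ge-C\eps^2$ from $t_0$ until the first break of the next junction. It follows that
$$
\sigma-C'\eps^2\le\rho\le\sigma\qquad\text{on }[t_0,t_0+R+1]\cap[t_1,t_2].
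$$
If this interval contains $t_2$, then $\sigma\le C'\eps^2$. Otherwise it covers the piece $[r,R]$ of a loop. In that case rigidity gives $\sigma\le(C_0+1)C'\eps^2$, provided that $\sigma\le1/C_0$.

Take $K\ge(C_0+1)C'$; note that this bound does not depend on $\cG_\eps$. We have shown that $\sigma\notin(K\eps^2,1/C_0]$. Since $\sigma$ is continuous in $t_2$ and vanishes at $t_2=t_1$, we always have $\sigma\le K\eps^2$.

Let $t_1\to-\infty$ and $t_2\to\infty$. The points of these geodesics nearest to $x_k(r)$ stay in a compact ball of one sheet. So a diagonal argument and (U1) give a complete geodesic $\gamma$ with $\dist(P(t),\gamma)\le K\eps^2$ for all $t$.

\step{3}{The geodesic is a trajectory.}

By Proposition~\ref{prop_tail}, the part of $\gamma$ which follows $x_k([r,L_k-r])$ has no singular points. Just before and just after a junction, $\gamma$ follows the loops along free flights of length $2r$. Its lines there are thus $O(\eps^2)$-close to the two lines of $z$. The directions of the latter differ by at least $c\omega\eps$, which is much larger than $\eps^2$. So $\gamma$ is not straight near the junction, and by (U2) it makes one transverse reflection. Hence $\gamma$ is regular, and Lemma~\ref{lemma_coord}(3) gives (2).

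In particular, $\gamma$ is $C_0$-rigid on an interval after each junction. By (U1), it stays within $2K\eps^2$ of any other complete geodesic satisfying (1). Uniqueness now follows from~\eqref{eq_unique}.

The two junctions adjacent to $x_k$ are $O(\eps)$-close to the endpoints of $x_k$. Both curves are geodesics, so (3) is the triangle inequality. For (4), consider the points of $\gamma$ at distance between $r$ and $3r$ from the given collision. They are a definite distance away from the scatterers, and by (U1) they are $O(\eps^2)$-close to points of the loop in the same sheets. So the incoming and outgoing lines are $O(\eps^2)$-close to those of the loop, and Lemma~\ref{lemma_coord}(3) applies.
\end{proof}

By uniqueness, no subsequence is needed in Step~2. Thus $\gamma$ depends measurably on the sequence of loops, and the construction commutes with the shift.

\begin{lemma}
\label{lemma_cells}
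One can choose $(a_0,y_0)\in U'$ so that $\mu(A_i\cap\cG_\eps)\ge c\,\omega\eps^{4d-5}$ for $i=1,2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma_coord}(1), $\mu(A_i)\asymp\omega\eps^{4d-5}$. A given collision belongs to $A_1\cup A_2$ for a set of parameters $(a_0,y_0)$ of volume $O(\omega\eps^{4d-7})$. By Fubini's theorem, the average of $\mu((A_1\cup A_2)\setminus\cG_\eps)$ over $U'$ is $o(\omega\eps^{4d-5})$.
\end{proof}

We make this choice. By Poincar\'e recurrence, for $i=1,2$ there is a loop $x^i$ which starts and ends in $A_i$. Apply Proposition~\ref{prop_shadow} to the two constant sequences and to the alternating sequence of $x^1$ and $x^2$. We obtain regular periodic orbits $\gamma_1$, $\gamma_2$ and $\gamma_{12}$, not necessarily primitive, with
\begin{equation}
\label{eq_periods}
n(\gamma_{12})=n(\gamma_1)+n(\gamma_2),\qquad
L(\gamma_{12})=L(\gamma_1)+L(\gamma_2)+O(\eps).
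\end{equation}

\section{Asymptotic formula for the multipliers}
\label{sec_multipliers}

In this section $Q$ is a Sinai table with finite horizon. Let $\eta_i$ be the $\eta$-coordinate of the first collision of $x^i$, and let $\xi_i$ be the $\xi$-coordinate of its last collision.

\begin{proposition}
\label{prop_multiplier}
Let $d=2$. One can remove a set of measure $o(\eps^2)$ from $\cG_\eps$, before applying Lemma~\ref{lemma_cells}, so that for fixed $\omega$ and $\eps\to0$
$$
\log\lambda(\gamma_{12})=\log\lambda(\gamma_1)+\log\lambda(\gamma_2)
+\log\frac{(\xi_1-\eta_1)(\xi_2-\eta_2)}{(\xi_1-\eta_2)(\xi_2-\eta_1)}+o(1).
$$
\end{proposition}

We first show that the shadowing is exponential. This holds in any dimension.

\begin{lemma}
\label{lemma_decay}
There is $\theta\in(0,1)$ with the following property. Let $x$ be one of the loops in Proposition~\ref{prop_shadow}, number its collisions $0,\dots,n$, and put $j^*=\min(j,n-j)$. Then the $j$-th flights of $x$ and $\gamma$, $0\le j<n$, lie on $O(\eps^2\theta^{2j^*})$-close lines. Their $j$-th collisions, $0\le j\le n$, are $O(\eps\theta^{j^*})$-close.
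\end{lemma}

\begin{proof}
Free flights are bounded below and the horizon is finite. So any sequence of regular trajectories has a subsequence which converges to a broken line with a transverse reflection at a positive time. A short segment around this reflection is sufficient. By Lemma~\ref{lemma_rigid}, there is therefore a constant $C$ such that every regular trajectory is $C$-rigid on every interval of length $C$.

Apply this to $\rho(t)=\dist(x(t),\gamma)$ on its two intervals of monotonicity in $[r,L-r]$. We get $\rho(t)\le C\eps^2e^{-c\min(t,L-t)}$. Each flight has a piece of definite length at a definite distance from the two scatterers which it joins. Near this piece the unfolding consists of one sheet, so the estimate for the lines follows.

For a positively curved scatterer, the point where a line enters it is a $\frac12$-H\"older function of the line. Indeed, at distance $s$ before this point the line is at least $cs^2$ away from the scatterer, for bounded $s$. This gives the estimate for the interior collisions. For $j=0,n$ it follows from Proposition~\ref{prop_shadow}(2).
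\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_multiplier}]
\step{1}{Removing other small angles.}

For $z\in M$, let $c_j(z)$ be the value of $\langle v,\nn\rangle$ at $T^jz$. We claim that, after removing a set of measure $o(\eps^2)$,
\begin{equation}
\label{eq_angles}
\sup_{z\in\cG_\eps}\ \sum_{j\ne0}\frac{\eps^2\theta^{2|j|}}{c_j(z)^2}=o(1).
\end{equation}
Fix $j_0$. By invariance, $\mu\{c_j^2<\eps^2\theta^{|j|}\}\le C\eps^2\theta^{|j|}$. So, outside a set of measure $C\eps^2\theta^{j_0}$, the terms with $|j|>j_0$ add up to at most $C\theta^{j_0}$.

By the Ansatz and time reversal, the trajectory of almost every $w\in U$ is regular for $t\ne0$. The numbers $c_j$, $0<|j|\le j_0$, are bounded below at collisions close to such a $w$. By dominated convergence, the subset of $\cC_\eps$ where one of them is less than $\sqrt\eps$ has measure $o(\eps^2)$. Outside this subset the terms with $|j|\le j_0$ add up to $O(\eps)$. Letting $j_0\to\infty$ slowly as $\eps\to0$ proves the claim.

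\step{2}{The mirror equation.}

Along a periodic orbit, let $\kappa_j$ be the curvature at the $j$-th collision and let $\tau_j$ be the following flight time. Let $s_j$ be the radius of curvature of the unstable wave front just before the collision. The mirror equation~\cite[Chapter~3]{CM} gives
\begin{equation}
\label{eq_mirror}
s_{j+1}=\tau_j+\frac{c_js_j}{2\kappa_js_j+c_j},\qquad
\lambda=\prod_j\frac{2\kappa_js_j+c_j}{c_j}.
\end{equation}
The numbers $\kappa_j,\tau_j,s_j$ are bounded and bounded away from zero. So the recursion is uniformly Lipschitz in $(c_j,\kappa_j,\tau_j)$. It is a uniform contraction in $s_j$, with derivative $c_j^2/(2\kappa_js_j+c_j)^2$.

For a loop $x$ with collisions $0,\dots,n$, run the recursion from $s_1=\tau_0$ and define
$$
\Lambda(x)=\sum_{j=1}^n\log(2\kappa_js_j+c_j)-\sum_{j=1}^{n-1}\log c_j.
$$
Use primes for the quantities along the part of a periodic orbit which shadows $x$. Since $c'_0=O(\eps)$, we have $s_1'-s_1=O(\eps)$. Lemma~\ref{lemma_decay} and the contraction property give $\sum_{j=1}^n|s_j'-s_j|=O(\eps)$. Thus the first sum in $\Lambda(x)$ changes by $O(\eps)$ when we pass to the primed quantities.

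The square of $\langle v,\nn\rangle$ is a Lipschitz function of the incoming line, because the derivative of the collision angle is $O(1/\langle v,\nn\rangle)$. Hence $|(c_j')^2-c_j^2|\le C\eps^2\theta^{2j^*}$ for $0<j<n$. By~\eqref{eq_angles}, applied at both ends of $x$, the second sum changes by $o(1)$.

\step{3}{The junctions.}

Let $c_{ik}$ be the value of $\langle v,\nn\rangle$ at the junction from $x^i$ to $x^k$. Step~2 gives
\begin{align*}
\log\lambda(\gamma_i)&=\Lambda(x^i)-\log c_{ii}+o(1),\\
\log\lambda(\gamma_{12})&=\Lambda(x^1)+\Lambda(x^2)-\log c_{12}-\log c_{21}+o(1).
\end{align*}
By Proposition~\ref{prop_shadow}(2), $c_{ik}=\frac12\kappa(a_0)(\xi_i-\eta_k)(1+o(1))$. Subtracting gives the formula.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem~\ref{thm_periodic}}

Suppose that $h_1$ and $h_2$ exist. Then~\eqref{eq_periods} gives
$$
\log\lambda(\gamma_{12})-\log\lambda(\gamma_1)-\log\lambda(\gamma_2)=O(\eps).
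$$
By the definition of $A_1$ and $A_2$, the cross-ratio in Proposition~\ref{prop_multiplier} is at least $1/(16\omega)$. Taking $\omega=1/32$ and $\eps\to0$ gives a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm_main}}

Let $Q$ be any table which satisfies the Ansatz. By Lemma~\ref{lemma_cells}, there are sets $G_i\subset A_i\cap\cG_\eps$ with $\mu(G_1)=\mu(G_2)=c\,\omega\eps^{4d-5}$. Put
$$
p=\omega^2,\qquad \beta=p\,\mu(G_1)=c\,\omega^3\eps^{4d-5}.
$$
We write $H(p)=-p\log p-(1-p)\log(1-p)$ and use the bounds $p\log\frac1p\le H(p)\le p\log\frac ep$.

\step{1}{Random marks.}

At each visit of an orbit to $G_i$, independently, place a mark of type $i$ with probability $p$. This gives an invariant probability $\widehat\mu$ on the space of marked orbits. The marks are conditionally independent given the orbit, so
\begin{equation}
\label{eq_gain}
h(\widehat\mu)=h(\mu)+2\mu(G_1)H(p)\ge h(\mu)+4\beta\log\frac1\omega.
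\end{equation}

Let $\Omega_0$ be the invariant set of orbits without marks, and let $h_0$ be its contribution to $h(\widehat\mu)$. Almost every other orbit is cut by its marks into a bi-infinite sequence of loops. Condition on having a mark at time zero, an event of probability $2\beta$. Then this sequence is stationary. Let $\pi$ be the law of one loop. Its initial type and its terminal type are both uniformly distributed on $\{1,2\}$.

Lift a loop so that it starts near $q_*$. Its \emph{word} consists of its two types, its itinerary, and the translate of $q_*$ near which it ends. There are countably many words. Two marked orbits with the same sequence of words lie in a common unfolding and are $O(\eps)$-close at all marks. By (U1) and~\eqref{eq_unique}, they coincide. So Abramov's formula gives
$$
h(\widehat\mu)=h_0+2\beta h_{\rm old},
$$
where $h_{\rm old}$ is the entropy of the process of words.

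\step{2}{Reconnection.}

Define a Markov chain of loops as follows. After a loop of terminal type $i$, choose the next loop independently, with law $\pi$ conditioned on having initial type $3-i$. The law $\pi$ is stationary for this chain. Let $h_{\rm new}$ be the entropy of its process of words.

Consider a finite partition of the set of words which determines both types. In the new chain it generates a Markov process, whose entropy is the conditional entropy of the partition given the initial type. In the old process the initial type of a loop is also determined by the preceding loop, so the entropy is at most the same number. Taking the supremum over such partitions gives $h_{\rm new}\ge h_{\rm old}$.

Form the tower over the new chain whose base has mass $2\beta$ and whose height is the number of flights of the current loop. By Kac's formula, its total mass is $1-\widehat\mu(\Omega_0)$. Proposition~\ref{prop_shadow} maps the tower equivariantly to regular orbits. Mark each junction with the terminal type of the preceding loop. Adding $\widehat\mu|_{\Omega_0}$ to the image measure gives an invariant probability $\widehat\nu$ on marked orbits. A marked orbit from the tower determines the sequence of words, and therefore
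\begin{equation}
\label{eq_reconnect}
h(\widehat\nu)\ge h_0+2\beta h_{\rm new}\ge h(\widehat\mu).
\end{equation}

Let $\nu$ be the $T$-invariant probability obtained from $\widehat\nu$ by forgetting the marks. The law of a single loop has not changed, so Proposition~\ref{prop_shadow}(3) gives
\begin{equation}
\label{eq_time}
\int\tau\,d\nu=\int\tau\,d\mu+O(\eps\beta).
\end{equation}

\step{3}{The cost of forgetting the marks.}

A junction of type $1$ joins a loop which ends in $A_1$ to a loop which starts in $A_2$. By Proposition~\ref{prop_shadow}(2), it lies in
$$
D_1=\{|\xi-a_0|\le3\omega\eps,\ \ |\eta-a_0|\le3\omega\eps,\ \ |y-y_0|\le C\eps^2\}.
$$
A junction of type $2$ lies in the set $D_2$ defined in the same way with $\omega$ replaced by $1$.

By Proposition~\ref{prop_shadow}(4), an unmarked collision of the tower which lies in $D_i$ comes from an interior collision of a loop in the $O(\eps^2)$-neighborhood $D_i'$ of $D_i$. The interior collisions of the loops are distributed in the new tower exactly as in the old one. Hence $\nu(D_i)\le2\beta+\mu(D_i')$. Now Lemma~\ref{lemma_coord}(1) gives
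$$
\nu(D_1)\le C\omega^3\eps^{4d-5}\le C'\beta,\qquad
\nu(D_2)\le C\eps^{4d-5}\le C'\omega^{-3}\beta.
$$
The third power of $\omega$ in the first bound comes from the density $\xi-\eta$.

A mark of type $i$ has probability $\beta$ and can occur only in $D_i$. So the conditional entropy of the mark at time zero, given the orbit, is at most $\sum_i\nu(D_i)H(\beta/\nu(D_i))$. It follows that
\begin{equation}
\label{eq_loss}
h(\widehat\nu)\le h(\nu)+\sum_{i=1}^2\beta\log\frac{e\,\nu(D_i)}{\beta}
\le h(\nu)+3\beta\log\frac1\omega+C\beta.
\end{equation}

\step{4}{Comparing entropy and time.}

Combining~\eqref{eq_gain}, \eqref{eq_reconnect} and~\eqref{eq_loss}, we obtain
\begin{equation}
\label{eq_entropy}
h(\nu)\ge h(\mu)+\beta\Big(\log\frac1\omega-C\Big).
\end{equation}
Fix $\omega$ so that the bracket is at least $1$. Then $h(\nu)\ge h(\mu)+\beta$. Together with~\eqref{eq_time}, this gives the second inequality of the theorem for small $\eps$. By Abramov's formula, the two sides of that inequality are the entropies of the flow for the suspension of $\nu$ and for $m$. \qed

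\subsection{Proof of Corollary~\ref{cor_holder}}

Let $\varphi$ be $\alpha$-H\"older with $0<\alpha\le1$. By Lemma~\ref{lemma_decay}, the sums of $\varphi$ along a loop and along the corresponding part of $\gamma$ differ by $O(\eps^\alpha)$. Together with~\eqref{eq_time}, this shows that the integrals of $\varphi+b\tau$ with respect to $\nu$ and $\mu$ differ by $O(\eps^\alpha\beta)$. For small $\eps$ this is less than the gain of entropy in~\eqref{eq_entropy}. \qed

\appendix

\section{The tail estimate}
\label{app}

\subsection{Detecting singular points}

For a scatterer $B$, let $f_B$ be the signed distance to $\partial B$, positive outside $B$. It is convex, and it is $C^2$ near $\partial B$. For small $\sigma>0$, let $\Delta_B(q)$ be the distance from $q$ to the union of the other scatterers, truncated so as to lie in $[\sigma,\sqrt\sigma]$. This function is $1$-Lipschitz. For a large constant $C_*$, define a weight on $Q\times S^{d-1}$ by
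$$
W_\sigma(q,v)=\sum_B\frac1{\Delta_B(q)}\,
\mathbf 1\Big\{f_B(q)\le C_*\sigma,\ \ |\langle v,\nabla f_B(q)\rangle|\le\frac{C_*\sigma}{\Delta_B(q)}\Big\}.
$$
As $\sigma\to0$, the supports of these weights accumulate only on $\Sigma$.

\begin{lemma}
\label{lemma_detect}
Let $\sigma$ be small, let $x$ be a regular trajectory, and let $\gamma$ be a geodesic with $\dist(x(t\pm r),\gamma)\le\sigma$. If $\gamma$ has a singular point within $r/2$ of $x(t)$ in the unfolding, then
$$
\int_{t-r}^{t+r}W_\sigma(x(u),\dot x(u))\,du\ge\frac13.
$$
\end{lemma}

\begin{proof}
By (U1), we can parametrize $\gamma$ by arc length so that $|\gamma(u)-x(u)|\le3\sigma$ for $|u-t|\le3r/4$. Let $\gamma(u_0)\in B$ be the singular point, so that $|u_0-t|\le r/2+3\sigma$. Put $\Delta=\Delta_B(x(u_0))$ and $I=[u_0-\Delta/2,u_0+\Delta/2]$. On $I$ we have $\Delta/2\le\Delta_B(x(u))\le3\Delta/2$. So it is enough to check that the indicator of $B$ equals $1$ on the middle half of $I$. If $\Delta\le10\sigma$, this holds as soon as $C_*\ge15$.

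Suppose that $\Delta>10\sigma$. On $I$ both curves stay in a ball which meets only $B$. Since $\gamma(u_0)$ is singular, (U2) shows that $\gamma$ is straight there. The function $\phi=f_B\circ\gamma$ has bounded second derivative, and it satisfies $\phi\ge-3\sigma$ and $\phi(u_0)\le0$. From
$$
\phi(u_0+s)+\phi(u_0-s)\le2\phi(u_0)+Cs^2
$$
and $\Delta^2\le\sigma$ we get $\phi\le C\sigma$ on $I$. Thus $0\le f_B\circ x\le C\sigma$ on $I$. The function $f_B\circ x$ is convex on $I$, so its derivative is $O(\sigma/\Delta)$ on the middle half. This proves the lemma when $C_*$ is large.
\end{proof}

\begin{lemma}
\label{lemma_mass}
We have $\int W_\sigma\,dm\le C\sigma$. Moreover, let $Z\subset\Sigma$ be a closed set of zero volume and let $\zeta>0$. Then $Z$ has an open neighborhood $\mathcal O$ in $Q\times S^{d-1}$ such that $\int_{\mathcal O}W_\sigma\,dm\le\zeta\sigma$ for all small $\sigma$.
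\end{lemma}

\begin{proof}
Only finitely many scatterers matter in a fundamental domain, so we consider one term. Its integral over $v$ is $O(\sigma/\Delta_B^2)$. By transversality, for $\sigma\le s\le\sqrt\sigma$ the part of the layer $\{0\le f_B\le C_*\sigma\}$ in $Q$ which is within $s$ of another scatterer has volume $O(\sigma s)$.

Fix $b\ge2$ and split the measure $\sigma^{-1}W_\sigma m$ into three parts.
\begin{itemize}
\item Where $\Delta_B=\sqrt\sigma$, it has density $\sigma^{-3/2}$ on a subset of the region $f_B\le C_*\sigma$, $|\langle v,\nabla f_B\rangle|\le C_*\sqrt\sigma$. This part has bounded mass, and its weak limits are bounded by a constant times the volume of $\Sigma_1$.
\item Where $\Delta_B\le b\sigma$, it has density at most $\sigma^{-2}$ and lies within $O(b\sigma)$ of $\Sigma_2$. This part has bounded mass, and its weak limits are bounded by $C(b)$ times the volume of $\Sigma_2$.
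\item The remaining part has mass $O(1/b)$. This follows by summing $\sigma/s$ over dyadic values $s\ge b\sigma$.
\end{itemize}
The first assertion follows. For the second, choose $b$ large, and then choose $\mathcal O$ so that its closure meets $\Sigma$ in a set of sufficiently small volume.
\end{proof}

\subsection{Rigidity near the singular set}

Call $z\in\Sigma$ \emph{good} if there is $C$ such that every regular trajectory whose position and velocity at time $0$ are $1/C$-close to $z$ is $C$-rigid on $[0,C]$. The good points form an open subset of $\Sigma$.

\begin{lemma}
\label{lemma_good}
Almost every point of $\Sigma$ is good.
\end{lemma}

\begin{proof}
We may assume that $z=(q,v)$ lies in $\Sigma_1$ with $q$ on exactly one scatterer, or in $\Sigma_2$ with $q$ on exactly two. If $z$ is not good, there are regular trajectories $x_k$ whose initial data converge to $z$ and which are not $k$-rigid on $[0,k]$.

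Near a transverse intersection of two convex scatterers, the number of collisions made before leaving a fixed small neighborhood is uniformly bounded~\cite{BFK}. Pass to a subsequence along which the order of these collisions is fixed and their times converge. After the collisions whose times tend to zero, the velocity converges to $gv$. Here $g$ belongs to the group generated by the reflections in the tangent hyperplanes at $q$, and an initial piece of the ray $(q,gv)$ lies in $Q$.

On $\Sigma_1$ we have $gv=v$. On $\Sigma_2$ there are countably many choices of $g$, and each preserves the measure on the sphere. So for almost every $z$, every vector $(q,gv)$ which can arise has the property stated in the Ansatz. Then $x_k$ converges to its trajectory, and Lemma~\ref{lemma_rigid} gives a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_tail}}

Put $\delta=K\eps^2$ and $\vartheta=1-1/C_0$. Given $\zeta>0$, we construct, for all small $\eps$, a set $\cG_\eps$ with the required property and with $\mu(\cC_\eps\setminus\cG_\eps)\le4\zeta\delta$. Letting $\zeta\to0$ slowly then proves the proposition.

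\step{1}{The exceptional sets.}

Discard the null set of collisions whose orbits are not regular or not recurrent. Let $F$ be the first return map of $\cC_\eps$. The \emph{excursion} of $z\in\cC_\eps$ is its trajectory from $z$ to $Fz$. For a weight $W\ge0$, let $\langle W\rangle(z)$ be the integral of $W$ over this excursion, extended by one unit of time at each end. Excursions are disjoint and last longer than $1$, so
\begin{equation}
\label{eq_kac}
\mu\{z\in\cC_\eps:\langle W\rangle(z)\ge1/3\}\le C\int W\,dm.
\end{equation}

We remove all $z$ which satisfy one of the following conditions.
\begin{itemize}
\item[(a)] $\langle W_{\delta\vartheta^{|i|-1}}\rangle(F^iz)\ge1/3$ for some $|i|>i_0$.
\item[(b)] $\langle\mathbf 1_{\mathcal O}W_\delta\rangle(F^iz)\ge1/3$ for some $|i|\le i_0$.
\item[(c)] $\langle W_{\zeta'\delta}\rangle(F^iz)\ge1/3$ for some $|i|\le i_0$.
\item[(d)] The trajectory of $z$ meets $\{W_\delta>0\}$ at a time $t$ with $r\le|t|\le S+1$.
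\end{itemize}
The parameters $i_0,\mathcal O,\zeta',S$ are chosen in this order, independently of $\eps$. We use~\eqref{eq_kac}, Lemma~\ref{lemma_mass} and the $F$-invariance of $\mu|_{\cC_\eps}$.

Condition (a) removes measure $O(\delta\vartheta^{i_0})$, which is at most $\zeta\delta$ for large $i_0$. The points of $\Sigma$ which are not good form a closed null set by Lemma~\ref{lemma_good}. We take $\mathcal O$ to be a neighborhood of this set for which (b) removes at most $\zeta\delta$. Condition (c) removes $O(i_0\zeta'\delta)$, which is at most $\zeta\delta$ for small $\zeta'$.

The compact set $\Sigma\setminus\mathcal O$ consists of good points. Hence there is $C_1$ such that, for small $\eps$, every regular trajectory which starts in $\{W_\delta>0\}\setminus\mathcal O$ is $C_1$-rigid on $[0,C_1]$. Choose
$$
S\ge2C_1+4\qquad\text{such that}\qquad 2(C_1^2+1)/S\le\zeta'.
$$
By the Ansatz and time reversal, the trajectory of almost every $w\in U$ stays away from $\Sigma$ for $r\le|t|\le S+1$. The same is true, uniformly, for collisions close to $w$. By dominated convergence, (d) removes measure $o(\eps^2)$. The remaining set is $\cG_\eps$.

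\step{2}{Absence of singular points.}

Let $x$ be as in the proposition, running from $z\in\cG_\eps$ to $z'=F^nz\in\cG_\eps$, and let $\gamma$ be the geodesic segment. The function $\rho(t)=\dist(x(t),\gamma)$ is convex and at most $\delta$ on $[r,L-r]$.

Suppose that $\gamma$ has a singular point. By (U1), it is $\delta$-close to some $x(t)$. We have $3r\le t\le L-3r$, since the rest of $x([r,L-r])$ is away from the scatterers. Lemma~\ref{lemma_detect} applies with every small positive
$$
\sigma\ge\rho_*:=\max\{\rho(t-r),\rho(t+r)\}.
$$
Take $\sigma=\delta$. Since neither $z$ nor $z'$ satisfies (d), we get $S\le t\le L-S$.

Let $t$ belong to the excursion of $F^jz$, where $0\le j<n$. Every excursion is $C_0$-rigid on its own piece $[r,R]$. If $\rho_*=\rho(t-r)$, then $\rho$ is non-increasing on $[r,t-r]$. This interval contains $j$ such pieces, so $\rho_*\le\delta\vartheta^j$. Otherwise $\rho$ is non-decreasing on $[t+r,L-r]$, and in the same way $\rho_*\le\delta\vartheta^{n-1-j}$. In either case, the excursion is that of $F^iz''$ for some $z''\in\{z,z'\}$ and some $i$ with $\rho_*\le\delta\vartheta^{|i|-1}$. Since $z''$ does not satisfy (a), Lemma~\ref{lemma_detect} forces $|i|\le i_0$.

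Since $z''$ does not satisfy (b), the trajectory visits $\{W_\delta>0\}\setminus\mathcal O$ at some time $u\in[t-r,t+r]$. So it is $C_1$-rigid on $[u,u+C_1]$. Convexity and the bounds $S\le t\le L-S$ give $|\rho'|\le2\delta/S$ on $[t-r,u+C_1]\cup[t-r,t+r]$. Therefore
$$
\rho_*\le\rho(u)+\frac{2\delta}S\le\frac{2(C_1^2+1)\delta}{S}\le\zeta'\delta.
$$
Lemma~\ref{lemma_detect} with $\sigma=\zeta'\delta$ now shows that $z''$ satisfies (c). This contradiction completes the proof. \qed

\end{document}
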